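\documentclass{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tens}{\otimes}

\begin{document}

\title{Orthogonal designs of every type by cochain twist}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for each $k$ there is a $t$ such that a symmetric orthogonal design $OD(2^tn;2^ts_1,\dots,2^ts_k)$ exists whenever $s_1+\dots+s_k\le n$. Earlier existence theorems needed $t$ to grow with the weights. The divisibility condition on the weights can be dropped if a small fixed proportion of the entries is left empty. The case of one variable proves the symmetric Hadamard conjecture for all orders divisible by a fixed power of two. The construction twists flat connections on the cube by the Clifford cochain and combines the resulting matrices by a symmetric form of weaving.
\end{abstract}

\maketitle

\section{Introduction}

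An orthogonal design $OD(n;s_1,\dots,s_k)$ is an $n\times n$ matrix $W$ with entries in $\{0,\pm x_1,\dots,\pm x_k\}$ such that $WW^T=(\sum s_ax_a^2)I$. The first examples are the multiplication tables of the complex numbers, quaternions and octonions. The basic problem of the subject \cite{GS} is to decide which types $(s_1,\dots,s_k)$ occur in which orders. By the Hurwitz--Radon theorem, $n$ must be divisible by a power of two depending on $k$. In this paper we show that, for weights divisible by a suitable power of two depending only on $k$, there is no further obstruction.

The closest earlier result is that of Ghaderpour and Kharaghani \cite{GK}, see also \cite{Gha}. For each type with $\sum s_a=n$ they construct an $OD(2^tn;2^ts_1,\dots,2^ts_k)$, with a bound on $t$ that grows logarithmically with the weights. Their work extends the theorems of Seberry \cite{Seb} and Craigen \cite{Cra} for Hadamard matrices, where the recent bound of \cite{DJ} is $t=6\lfloor\frac1{40}\log_2n\rfloor+10$. Whether $t$ can be bounded is listed as open even in that case \cite{EKLO}, although partial Hadamard matrices with $n-O(n^{3/4})$ rows are now available \cite{Part}. For symmetric Hadamard matrices the known exponent also depends on the odd part of the order, see \cite{Skew}. We prove the following.

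\medskip\noindent{\bf Theorem A.} {\em For every $k$ there is $t=t(k)$ such that a symmetric $OD(2^tn;2^ts_1,\dots,2^ts_k)$ exists for all integers $n\ge1$ and $s_a\ge0$ with $\sum s_a\le n$.}

\medskip\noindent{\bf Theorem B.} {\em For every $k$ and $\epsilon>0$ there is $t'$ such that a skew-symmetric $OD(n;s_1,\dots,s_k)$ exists whenever $2^{t'}\mid n$ and $\sum s_a\le(1-\epsilon)n$.}

\medskip
One cannot take $\epsilon=0$, even without skew-symmetry, since Robinson showed that there is no $OD(n;1,1,1,1,1,n-5)$ for $n>40$ \cite{Rob}. For $k=1$, Theorem A gives a symmetric weighing matrix of order $n$ and weight $w\le n$ whenever a fixed power of two divides both. Taking $w=n$ answers the question in \cite{EKLO}, with symmetric matrices. Our constants are very large and we do not estimate them. We do not reach the Hadamard conjecture itself, or skew Hadamard matrices.

We use a cochain twist, as in Majid's paper \cite{Maj}, where one solves a problem in a commutative setting and then inserts the signs of a cochain on $\Z_2^e$. Section~2 applies such a twist to operators that resemble the hermitian flat connections on the cube of \cite[Section 5.3]{Maj}, taken with matrix values. It produces orthogonal matrices whose supports are prescribed sets of cosets in a finite abelian group. Such a group must have large subgroups, so its order cannot be an arbitrary $n$. Section~3 therefore writes $n$ as the sum of the orders of three groups and explains how to weave matrices on them into one symmetric matrix. Section~4 proves Theorem A by induction on the number of small weights, and Section~5 deduces Theorem B.

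We also note the origins of several devices. The Clifford cochain is from \cite{AM}. Its combination with Golay pairs in Section~2.2 is essentially Craigen's signed group method \cite{Cra}. Placing unrelated matrices on rank one blocks goes back to Kharaghani \cite{Kha} and to Craigen's weaving \cite{Cra2}. The use of Paley matrices to balance pieces of different orders is suggested by Miyamoto's construction \cite{Miy}.

\section{Orthogonal matrices by cochain twist}

We say `design' for orthogonal design, and call a matrix {\em full} if it has no zero entry. Intervals such as $[0,\ell)$ consist of integers, and $[\ell]$ is a set of size $\ell$. For matrices over a group ring, $*$ is transposition combined with inversion in the group. It becomes the transpose in the regular representation. We fix the anticommuting matrices
\[ H=\begin{pmatrix}1&1\\1&-1\end{pmatrix},\qquad H'=\begin{pmatrix}1&-1\\-1&-1\end{pmatrix}.\]
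Besides K\"onig's edge-colouring theorem for regular bipartite multigraphs, we quote four results.

\smallskip
(F1) There is a Hadamard matrix of order $4v^4$ for every odd $v$ \cite{MX}.

(F2) Call an odd $m$ a {\em Turyn number} if $2m-1$ is prime. There is then a symmetric matrix $C$ of order $2m$, made of four circulant blocks, with zero diagonal, other entries $\pm1$, and $C^2=(2m-1)I$ \cite{GoS,Tur}.

(F3) There is an absolute $s_0$ such that, for each $\eta>0$, every large integer $\ell$ is a sum of at most $s_0$ fourth powers having no prime factor above $\ell^\eta$ \cite{Har,DS}. By the Hilbert--Waring theorem we may assume that every positive integer is a sum of at most $s_0$ fourth powers.

(F4) The least prime in a reduced residue class modulo $q$ is at most $q^{O(1)}$ \cite{Lin}.

\subsection{Twisted connections on the cube}

Let $\phi_1,\dots,\phi_e$ be matrices such that all the $\phi_i,\phi_j^*$ commute. For $g\in\Z_2^e$ put $\phi^i(g)=\phi_i$ if $g_i=0$ and $\phi^i(g)=\phi_i^*$ if $g_i=1$. This is a hermitian flat connection on the cube, so its covariant translations along the basis vectors $\vec e_i$ commute. We twist them by the cochain
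\[ F(a,b)=(-1)^{\sum_{i<j}a_ib_j}.\]
Thus $\rho_i$ has entry $F(\vec e_i,g)\phi^i(g)$ in position $(g,g+\vec e_i)$ and is zero elsewhere. The sign does not involve $g_i$, so $\rho_i^*=\rho_i$ and $\rho_i^2=I\tens\phi_i\phi_i^*$. For $i\ne j$ the $(g,g+\vec e_i+\vec e_j)$ entry of $\rho_i\rho_j$ is
\[ F(\vec e_j,\vec e_i)F(\vec e_i,g)F(\vec e_j,g)\phi^i(g)\phi^j(g),\]
which changes sign when $i,j$ are exchanged. Hence the {\em twisted sum} $D=\sum\rho_i$ obeys
\begin{equation}\label{tw} D^*=D,\qquad D^2=I\tens\sum_i\phi_i\phi_i^*.\end{equation}
If $\phi_0=\phi_0^*$ commutes with all the $\phi_i$, we may also add $(-1)^{\sum g_i}\phi_0$ in position $(g,g)$. This anticommutes with $D$ and adds $\phi_0^2$ to the sum in (\ref{tw}). We say that $\phi_0$ is {\em placed on the diagonal}.

\subsection{Gates}

Let $M$ be a finite subset of an abelian group. An {\em $M$-gate} is a square matrix $P$ over the group ring such that $PP^*=|M|I$ and each row contains every element of $M$ exactly once, with a sign, and nothing else. The product of an $M$-gate and an $M'$-gate is an $(M+M')$-gate, provided the sums are all distinct. Direct sums of $H\,{\rm diag}(1,z)$ give $[0,2)$-gates of every even size, where $z$ generates $\Z$.

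We claim that {\em for odd $w$ there is a $[0,w)\times\Z_2^2$-gate whose size is a power of two between $16$ and $16w^4$. If $w$ is a fourth power, there is one of every size $\kappa\ge16w^5$ divisible by $4$.}

Write $(w-1)/2$ as a sum of $r$ distinct powers of two, so that $2^r\le w$, and cut $[1,(w-1)/2]$ into intervals $I_i$ of these lengths. Let $A_i,B_i$ be a Golay pair supported on $I_i,-I_i$ respectively. Thus their coefficients are $\pm1$ and $A_iA_i^*+B_iB_i^*=2|I_i|$. Such pairs come from $(1,1)$ by the recursion $(A,B)\mapsto(A+z^\ell B,A-z^\ell B)$, where $\ell$ is the current length. Let $\psi$ be a nontrivial character of $\Z_2^2$, and take the twisted sum of the $4r+4$ elements
\[ \tau,\qquad \tau(A_i+\psi(\tau)B_i),\qquad \tau\in\Z_2^2,\quad 1\le i\le r.\]
Its square is $4wI$. The supports of these elements are invariant under $*$ and partition $[-\frac{w-1}2,\frac{w-1}2]\times\Z_2^2$. After a shift we have a gate of size $2^{4r+4}$.

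If $w$ is a fourth power, multiply a Hadamard matrix of order $4w$ from (F1) on the right by the diagonal matrix listing $[0,w)\times\Z_2^2$. This is a gate of size $4w$. The two sizes have greatest common divisor $4$ and product at most $64w^5$, so direct sums give all the stated $\kappa$.

\subsection{Matrices supported on boxes}

Let $h$ be an odd fourth power and $\kappa=16h^2$. Let $R\subset Z\subset X$ be finite abelian groups with $|Z/R|=h^2$ and $|X|\le h^\alpha$. Here $\alpha$ is an integer and $h$ is large in terms of $\alpha$. A {\em box} is a set
\[ S=g_0+Z+[0,\ell_1)g_1+\dots+[0,\ell_4)g_4\subset X\]
in which all the sums are distinct. It is {\em good} if each $\ell_i$ is a fourth power with no prime factor above $h^{1/10}$. By (F3), every box is a disjoint union of at most $s_0^4$ good boxes. Put $E=\Z_2^4\times(\Z_2^2)^{4(5\alpha+1)}$.

We claim the following. {\em Given good boxes $S_1,\dots,S_e$, possibly empty, with variables $y_i$ attached, there is a matrix $\Psi$ over the group ring of $X/R\times E$, indexed by $\Z_2^e\times[\kappa^e]$, with $\Psi\Psi^*$ a scalar quadratic form. Each entry between $g$ and $g+\vec e_i$ is $y_i$ times a signed sum of all the elements of $((-1)^{g_i}S_i/R)\times E$. All other entries vanish.}

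First take one good box $S$ and one side $\ell_i=v^4$. Starting from the odd prime factors of $v$, merge any two factors that are both at most $h^{1/20}$. The odd part of $v$ becomes a product of at most $5\alpha+1$ numbers $v'\le h^{1/10}$, and we pad with $1$'s to get exactly this many. Each $w=v'^4$ has $16w^5\le\kappa$, so has a gate of size $\kappa$. We give each of these gates its own factor $\Z_2^2$ of $E$, and use $[0,2)$-gates for the power of two in $\ell_i$. In each gate replace $z$ by the multiple of $g_i$ given by its place in the mixed radix expansion of $[0,\ell_i)$.

Let $Q$ be the diagonal matrix listing the $\kappa$ elements of $(g_0+Z/R)\times\Z_2^4$, multiplied on the right by all the gates of all four sides. Then $QQ^*$ is a positive integer multiple of $I$, so $Q^*Q=QQ^*$. Moreover each element of $(S/R)\times E$ occurs exactly once in the whole of $Q$, so that its coefficient is a signed matrix unit. For an empty box put $Q=0$.

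Next identify $[\kappa]$ with $\Z_{4h}^2$. Let $H_1,H_2,H_3$ act by a Hadamard matrix of order $4h$ on each horizontal, vertical and diagonal line respectively, as in \cite{WB}. Lines of different families meet once. Hence $G=H_1H_3$, $G'=H_3^TH_2$ and $GG'/4h=H_1H_2$ are all Hadamard matrices. Let $Q_i$ be the matrix for $S_i$, acting on the $i$th factor of $[\kappa]^e$, and let $D$ be the twisted sum of the $y_iQ_i$. Then
\[ \Psi=(4h)^{1-e}(I\tens G^{\tens e})\,D\,(I\tens G'^{\tens e})\]
has the required properties. Indeed, the coefficient of a group element in the $i$th term is a tensor product of one column of $G$ times one row of $G'$ with $e-1$ copies of $H_1H_2$, up to sign.

\section{Symmetric weaving}

\subsection{The general construction}

Let $W$ be a symmetric design whose index set is divided into {\em cells} of size $r$, each identified with $\Z_r$. Give each cell one of $\vartheta$ {\em shapes}. Let $r$ and $\lambda$ be powers of two. Suppose that for every ordered pair of shapes $(\sigma,\sigma')$ we have $\lambda^2$ disjoint subsets of $\Z_r^2$, called {\em labels}, with the following properties.

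\smallskip
(W1) Between any two cells of these shapes, equal or not, each label contains exactly one nonzero entry of $W$, and there are no other nonzero entries.

(W2) The labels for $(\sigma',\sigma)$ are the transposes of those for $(\sigma,\sigma')$. Exactly $\lambda$ of the labels for $(\sigma,\sigma)$ are their own transposes.
\smallskip

Then {\em there is a full symmetric design of type proportional to that of $W$, whose order is $r^2\lambda^{2r\vartheta}$ times the order of $W$.}

By (W2) we can number the labels by $\Z_\lambda^2$ so that transposition exchanges the coordinates. Let $\chi_{\sigma\sigma'}(a,b)$ be the first coordinate of the label containing $(a,b)$, or $0$ if there is none. By (W1), between any two cells there is exactly one nonzero entry $(a,b)$ with given values of $\chi_{\sigma\sigma'}(a,b)$ and $\chi_{\sigma'\sigma}(b,a)$.

Let $\mathcal K$ be the set of pairs $\xi=(f,u)$ with $f:\{\text{shapes}\}\times\Z_r\to\Z_\lambda$ and $u\in\Z_r$. For a position $a$ in a cell of shape $\sigma$ define
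\[ {\rm col}(a,\xi)=(u+a,f(\sigma,a)),\qquad {\rm row}(a,\xi):(\sigma',v)\mapsto f(\sigma',v-u)-\chi_{\sigma\sigma'}(a,v-u).\]
Let $b$ be a position in a cell of shape $\sigma'$. The equations ${\rm row}(a,\xi)=\varphi$ and ${\rm col}(b,\xi)=(v,z)$ force $u=v-b$ and then determine $f$. So they have one solution if
\begin{equation}\label{lab}\chi_{\sigma\sigma'}(a,b)=z-\varphi(\sigma',v)\end{equation}
and none otherwise.

Now tensor $W$ with the flip of $\mathcal K\times\mathcal K$, which gives another symmetric design. Assign the index $(\mathcal C,a,\xi,\xi')$, where $\mathcal C$ is a cell, to the set named $(\mathcal C,{\rm row}(a,\xi),{\rm col}(a,\xi'))$. Each such set has $r^2\lambda^{r\vartheta-1}$ members. A nonzero entry joins $(\mathcal C,a,\xi,\xi')$ to some $(\mathcal C',b,\xi',\xi)$. Applying (\ref{lab}) to $\xi$ and to $\xi'$, we see that between any two sets there is exactly one nonzero entry. Conjugating by a tensor power of $H$ on each set therefore gives a full design.

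\subsection{Three groups}

Suppose that $K$ is large, $32\mid n$, and
\begin{equation}\label{n} n=KU+(K+1)U+K(K+1)b,\qquad 1.19<\frac U{(K+1)b}<\frac U{Kb}<1.21.\end{equation}
The three summands are the orders $N_{12},N_{13},N_{23}$ of
\[ X_{12}=\Z_U\times\Z_K,\qquad X_{13}=\Z_U\times\Z_{K+1},\qquad X_{23}=\Z_{K(K+1)b}.\]
For each $i$, the two groups bearing the index $i$ have natural maps $\pi_i$ onto cyclic groups, as follows.
\[\begin{array}{c|c|c|c}
i&\text{short group}&\text{long group}&|\ker\pi_i|\\ \hline
1&X_{12}\to\Z_K&X_{13}\to\Z_{K+1}&U\\
2&X_{23}\to\Z_{(K+1)b}&X_{12}\to\Z_U&K\\
3&X_{23}\to\Z_{Kb}&X_{13}\to\Z_U&K+1\end{array}\]
The kernels are cyclic. Write $a_i$ and $a_i+\delta_i$ for the orders of the two images, so that $2\delta_i\le a_i$. We call the least nonnegative representative of $\pi_i(x)$ the {\em $i$-height} of $x$.

An {\em $i$-link} consists of a point $x$ of the short group and a point $x'$ of the long group with the same $i$-height $p\in[0,a_i)$. If $i\ne1$ and $p<\delta_i$, it also contains an {\em extra} point $x''$ of the long group, of height $p+a_i$. For $i=1$ the extra points are those of $X_{13}$ with $1$-height $K$, and they belong to no $1$-link.

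We claim that {\em the $n$ points of the three groups can be divided into clusters of size $32$ such that, for each $i$, the points of a cluster in the two groups bearing $i$ split into $i$-links, together with extra points when $i=1$.}

For $i=2,3$ give each $x\in X_{23}$ an {\em $i$-place} of height $\pi_i(x)$, and a second one of height $\pi_i(x)+a_i$ if $\pi_i(x)<\delta_i$. Each height in $[0,U)$ then has $K$ places with $i=2$ and $K+1$ places with $i=3$. Mark one $3$-place of each height. The {\em excess} of $x$ is its number of $2$-places minus its number of unmarked $3$-places. The excesses lie in $\{-1,0,1,2\}$ and sum to zero. Hence $X_{23}$ splits into packets with excesses $(0)$, $(1,-1)$ or $(2,-1,-1)$. The size of a packet, counting both points and places, is at most $15$, and the sizes sum to $n$.

Put $N=N_{23}$. At most $U=O(N/K)$ packets contain a marked place, and the others have size $3$, $5$ or $8$. For $i=2,3$ the proportion of points with two $i$-places is $\delta_i/a_i\in(0.19,0.21)$. So at least $0.58N-U$ unmarked packets have size $3$, and between $0.19N-3U$ and $0.21N$ have size $5$ or $8$. Join each of size $5$ to one of size $3$. Complete each marked packet to size $32$ by packets of sizes $3$ and $8$, which is possible because these generate every integer from $14$ on. There remain $n_3\le N$ packets of size $3$ and $n_8\ge N/8$ of size $8$, with $32\mid3n_3+8n_8$. Thus $8\mid n_3$. Use eight of size $3$ with one of size $8$ as often as possible, and take the rest in fours. All packets now have size $32$ and excess zero.

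In each packet match the $2$-places with the unmarked $3$-places. Joining the heights of matched places gives a $K$-regular bipartite multigraph. Colour its edges properly by $[0,K)$, and give the marked places colour $K$. Replace a place of height $p$ and colour $p'$ by the point $(p,p')$, taken in $X_{12}$ for a $2$-place and in $X_{13}$ for a $3$-place. Every point is used once, and the packets become the required clusters.

The {\em shape} of a cluster is its isomorphism class as a set divided among the three groups, with its links and extra points. The number of shapes is bounded by an absolute constant. We fix an identification of all the clusters of each shape.

\subsection{Cancellation along links}

For a group $X$ bearing the index $i$ let $T_i=\pi_i^{-1}[0,\delta_i)$. Its {\em $i$-list} consists of the two sets $X,T_i$ if $X$ is short, and of the one set $X\setminus T_i$ if $X$ is long. In both cases the sizes add up to the order of the other group bearing $i$.

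Take two clusters, with $g_X$ and $g'_X$ points in $X$. A {\em test} is a triple $(x,y,S)$, where $x$ is in the first cluster, $y$ is in the second, both lie in one group $X$, and $S$ is a member of one of the two lists of $X$. It is true if $y-x\in S$. We claim that {\em there are $\sum_{X\ne X'}g_Xg'_{X'}$ disjoint bundles of tests, depending only on the two shapes, such that each bundle has exactly one true test and all remaining tests are false.}

Fix $i$ and drop it from the notation. Each test $(x,y,X)$ on the short group is a bundle by itself. We write the other tests as pairs, since $S$ is then determined. First let $i\ne1$, and take a link $x,x'$ of height $p$ and a link $y,y'$ of height $v$. The test $(x,y)$ is true exactly when $v$ or $v+a$ lies in $[p,p+\delta)$. A test from $x'$ is false exactly when the height of its second point lies in that interval, which is contained in $[0,a+\delta)$.

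{\bf Case 1: $v\ge\delta$.} There is no $y''$, and $\{(x,y),(x',y')\}$ is a bundle.

{\bf Case 2: $v<\delta\le p$.} The interval misses $[0,\delta)$. The bundles are $\{(x',y')\}$ and $\{(x,y),(x',y'')\}$.

{\bf Case 3: $v,p<\delta$.} The interval misses $[a,a+\delta)$. The bundles are $\{(x',y'')\}$ and $\{(x,y),(x',y')\}$.

If $x''$ is present, its tests are false on the heights $[p+a,a+\delta)\cup[0,p)$. So $\{(x'',y')\}$ is a bundle in Case~1, and $\{(x'',y'),(x'',y'')\}$ is one in Case~3. Which case occurs depends only on the presence of extra points.

For $i=1$ we use $\{(x,y),(x',y')\}$ for each pair of links. A test between an extra point and a linked point, in either order, is true and forms a bundle. A test between two extra points is false.

Let the clusters have $g,g'$ points in the short group and $\bar g,\bar g'$ in the long one. For every $i$, the pair $x,x'$ gives $g'+\bar g'$ bundles and an extra point $x''$ gives $g'$. The total is $g(g'+\bar g')+(\bar g-g)g'=g\bar g'+\bar gg'$. Summing over $i$ proves the claim.

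\section{Symmetric designs of every type}

We now prove Theorem A. By adding a variable which is later set to zero, and discarding variables of weight zero, we may assume that $\sum s_a=n$ with all $s_a>0$. Let $s_1$ be the largest weight. Tensoring with $H$ raises $t$, so any bounded $t$ suffices. Here `bounded' means bounded in terms of $k$. Multiplying all the weights by a bounded power of two, we may also assume that $32\mid n$ and that $n$ is large.

We use induction, for all $k$ at once, on the number of distinct values among the weights that are less than $n/22k$.

\subsection{The small weights}

Fix a power of two $c\ge4k+4$. A constant $c_1\ge2$, an integer depending only on $k$, will be specified in Section~4.2. Among the $k+1$ integers $\alpha=10c_1,10c_1^2,\dots,10c_1^{k+1}$ there is one such that, with $y=n^{1/\alpha}$, no weight lies in $(y,y^{c_1}]$. Note that $y^{c_1}\le n^{1/10}$. Call $a$ {\em small} if $s_a\le y$ and {\em large} otherwise. The index $1$ is large, and small weights are less than $n/22k$. In particular there are none at the start of the induction.

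Put $\Sigma=2c\sum_{a\ \rm small}s_a$ and $(p_1,p_2,p_3)=(5,7,11)$. Let $u_i$ be a power of $p_i$ in $[2\Sigma,22\Sigma)$, or $u_i=1$ if $\Sigma=0$. We claim that for $u=u_i$ {\em there are commuting full symmetric matrices $A,B$ of order $du$, with $d$ a bounded power of two, such that $A$ is Hadamard and $B$ is a design with}
\[ B^2=d\Big((u-\Sigma)x_1^2+\sum_{a\ \rm small}2cs_ax_a^2\Big)I.\]

If $\Sigma=0$ take $A=1$ and $B=x_1$. Otherwise list the weights $u-\Sigma$ and $2cs_a$, for small $a$, twice each. This is a type with $k'\le2k$ variables and sum $2u$. Both $u-\Sigma$ and the largest of the $2cs_a$ are at least $2u/22k'$, so the induction hypothesis applies. It gives a full symmetric design $B_1(x)+B_2(x')$ of order $2d_0u$, where $x,x'$ are the two sets of variables. The summands anticommute. Let $P_1$ be the all-ones matrix of order $2$ and $P_2=2I-P_1$. Then
\[ B=H\tens(P_1\tens B_1(x)+P_2\tens B_2(x)),\qquad A=H'\tens(P_1\tens B_2(1)+P_2\tens B_1(1))\]
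have the required properties with $d=8d_0$. Here $B_j(1)$ has all its variables set to $1$. We take the same $d$ for all three $u_i$.

\subsection{Choice of the groups}

Let $e$ be the bound, depending only on $k$, on the number of good boxes in Section~4.3. Choose a power $h_i$ of $p_i^4$ in $[y,11^4y)$ and put $q_i=u_ih_i^{2e+2}$. We shall make $K$ and $U$ even. The subgroup $X_{ij}[2]$ of elements killed by $2$ then has order $n_{ij}$, where $n_{12}=4$ and $n_{13}=n_{23}=2$.

For each ordered pair $(i,j)$ of distinct indices we choose Turyn numbers $m_0$, and $m_a,m_a'$ for each large $a$. They are all to be divisible by $q_j$ and by neither of the other two primes among $p_1,p_2,p_3$. Put
\[ v_a=\begin{cases}cs_a& a\text{ small},\\ m_a+m_a'& a\ne1\text{ large},\\ m_1+m_1'+(u_i+n_{ij})m_0-\Sigma/2& a=1.\end{cases}\]
We require that
\begin{equation}\label{cong} v_a\equiv cs_a\pmod{q_i}\quad\text{for all }a.\end{equation}

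To achieve this, take $m_0\equiv1$ modulo $q_i$. Since $p_i\ge5$, any residue modulo $q_i$ is a sum of two residues $m$ with $p_i\nmid m(2m-1)$. This fixes $m_a,m_a'$ modulo $q_i$. Now choose all the numbers, for all six pairs, one after another. Require each to be odd, to be $0$ modulo $q_j$, to have its fixed residue modulo $q_i$, and to be $1$ modulo the third prime. Require it also to be $1$ modulo the part of the product of all earlier choices that is prime to $385$. These conditions put $2m-1$ in a reduced residue class, so (F4) applies.

Let $M_j$ be the product of the numbers chosen for the two pairs $(i,j)$. Then $M_1,M_2,M_3$ are odd and pairwise coprime. For large $y$ we have $q_i\le y^{2e+5}$, and (F4) was used at most $6(2k+1)$ times. So $c_1$ can be fixed in advance, in terms of $k$ alone, such that $2M_1M_2M_3$ and all the $v_a$ are at most $y^{c_1}$. In particular $v_a\le cs_a$ for all $a$.

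Choose $0<K\le2M_1M_2M_3$ with
\[ K\equiv1\pmod{M_1},\qquad K\equiv0\pmod{2M_2},\qquad K\equiv-1\pmod{M_3}.\]
Then $K\ge y$, and $M_1(2K+1)$ is prime to $K(K+1)$. The multiples $U$ of $M_1$ solving the equation in (\ref{n}) form a progression with difference $M_1K(K+1)=O(n^{3/10})$. The inequalities in (\ref{n}) allow an interval of values of $U$ whose length is of order $n/K\ge n^{9/10}$. So (\ref{n}) can be satisfied, and $U$ is even because $n$ is. For each $j$ we now have $M_j\mid|\ker\pi_j|$.

\subsection{Six layers}

Consider a matrix indexed by $\mathcal I\times X$, and call the elements of $\mathcal I$ {\em slots}. We say that the block between two slots has {\em support} $S\subset X$ if its $(x,x')$ entry is nonzero exactly when $x'-x\in S$.

For each ordered pair $(i,j)$ we construct a symmetric design over $X=X_{ij}$, called the {\em layer} $(i,j)$. Write $N=|X|$ and let $o$ be the third index. Let $R_0\subset R\subset Z_i$ be the subgroups of $\ker\pi_i$ of orders $u_i$, $u_ih_i^{2e}$, $q_i$. Let $\Gamma_0,\Gamma_a,\Gamma_a'$ be the subgroups of $\ker\pi_j$ of orders $m_0,m_a,m_a'$. The {\em thin sets} of the layer are the subgroups
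\[ \Gamma_a,\ \Gamma_a'\quad(a\text{ large}),\qquad \Gamma_0+R_0,\qquad \Gamma_0+X[2].\]
Their number $l\le c/2$ is the same for all layers, and they all contain $Z_j$. Their orders add up to $w_i=\sum_av_a$, which is $0$ modulo $q_j$ and $cn$ modulo $q_i$. Write $w_j$ for the corresponding sum in the opposite layer $(j,i)$.

The {\em dense sets} of the layer are of three kinds.

\smallskip
(i) We take $2c$ copies of the $i$-list of $X$, of total size $2cN_{io}$.

(ii) We take the complements of the thin sets of the opposite layer, of total size $lN-w_j$, with one modification. The last thin set of that layer is $\{x:2x\in\Gamma\}$, where $\Gamma$ is its subgroup $\Gamma_0$. We write its complement as $S\sqcup(-S)$ and use two copies of $S$ instead. Explicitly, if $X/\Gamma=\Z_f\times\Z_{f'}$, then $S$ is the preimage of the pairs $(x,x')$ with $0<x<f/2$, or with $2x=0$ and $0<x'<f'/2$.

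(iii) We share $2(c-l)$ further copies of $X$ with the opposite layer, taking a part of total size
\[ \tau_i=(c-l)N+c(N_{jo}-N_{io})+w_j-w_i.\]
Here $\tau_i+\tau_j=2(c-l)N$. Both are positive, because $|N_{jo}-N_{io}|\le0.21N$ and $w_i,w_j\le kn^{1/10}$. Modulo $q_i$ we have $\tau_i\equiv cN_{jo}-w_i\equiv cn-cn=0$. Likewise $q_j\mid\tau_j$, so both are multiples of $q_iq_j$. We can therefore share out whole copies, except for one copy which is cut along the lexicographic order of $X/(Z_i+Z_j)$.
\smallskip

The sizes of the dense sets add up to $cn-w_i=\sum_a(cs_a-v_a)$. Every subquotient of $X$ is a product of two cyclic groups. Hence each dense set is a disjoint union of at most three boxes for $Z=Z_i$. List the cosets of $Z_i$ in these boxes, going through each box lexicographically. By (\ref{cong}) we can cut the list into $k$ pieces containing $cs_a-v_a$ points, and we attach $x_a$ to the $a$th piece. A lexicographic interval in a box is a disjoint union of at most seven boxes. After subdividing as in Section~2.3, we have at most $e$ good boxes, where $e$ depends only on $k$. Pad with empty boxes to exactly $e$, and let $\Psi$ be the matrix of Section~2.3 with $h=h_i$.

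The elements of $X$ of order prime to $p_i$ form a subgroup acting freely on $X/R$. Choose a section of $X\to X/R$ that is equivariant for it, and coset representatives for $R_0$ in $R$. This identifies
\[ X=R_0\times R/R_0\times X/R,\]
with translations by $\Gamma_0,\Gamma_a,\Gamma_a',X[2]$ acting on the last factor only. Let $A,B$ act on $[d]\times R_0$. Write $[\kappa^e]=[16^e]\times R/R_0$ and take $\Psi$ in the regular representation. For $\Gamma=\Gamma_0,\Gamma_a,\Gamma_a'$, regard the matrix of (F2) as a $2\times2$ matrix $C_\Gamma$ over the group ring of $\Gamma$, and put $V_\Gamma=H\tens C_\Gamma+H'\tens I$. The {\em terms} of the layer are
\begin{gather*}
\Psi\tens A,\qquad x_aV_{\Gamma_a},\quad x_aV_{\Gamma_a'}\quad(a\text{ large}),\\
x_1H\tens C_{\Gamma_0}\tens A+H'\tens I\tens B,\qquad x_1V_{\Gamma_0}\tens\bigotimes_{\gamma}(H+\gamma H'),
\end{gather*}
where $\gamma$ runs over a basis of $X[2]$. Each term acts on its own tensor factors of the slot set and as the identity on the others, except that the factor $[d]$ is shared. Since $AB=BA$ and translations commute, all the terms and their transposes commute.

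Each term is a design, and all but the first are symmetric. The nonzero blocks of the first have the good boxes or their negatives as supports. The nonzero blocks of each other term have the corresponding thin set as support. The term containing $B$ has $4d$ nonzero blocks in each row of slots, and its square is
\[ 2\big((2m_0-1)du_ix_1^2+B^2\big)=4d\Big((u_im_0-\Sigma/2)x_1^2+\sum_{a\ \rm small}cs_ax_a^2\Big).\]

In each term, the number of blocks in a row of slots belonging to a given box or thin set is a bounded power of two. Tensor each term with a tensor power of $H$, on a new slot factor, to make this number the same value $\omega$ in all terms of all six layers. The first term then gives $x_a$ the weight $\omega(cs_a-v_a)$, and the others together give it $\omega v_a$.

The layer is the twisted sum of the terms, with the last one placed on the diagonal. By Section~2.1 it is a symmetric design of type $(\omega cs_1,\dots,\omega cs_k)$. Its number of slots is $|\mathcal I|=2^{l+e}\omega^{l+1}/d$, the same for all layers. Put $\mu=\omega|\mathcal I|/2$. Each nonempty good box $S$ accounts for $\mu$ pairs of mutually transposed blocks, with supports $S$ and $-S$. Each thin set accounts for $2\mu$ blocks. The $|\mathcal I|$ diagonal blocks all belong to the last thin set.

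\subsection{Weaving the layers}

Take the direct sum of the layers $(i,j)$ and $(j,i)$. A {\em class for $S$} will mean a set of blocks whose supports partition $S$. We divide all the nonzero blocks into classes, compatibly with transposition.

Assembling boxes, each dense set gives $\mu$ classes for that set, together with their transposes. We combine a class for a complement in (ii) with a block for the corresponding thin set, and their transposes likewise. This gives transposed pairs of classes for $X$. We do the same with the two parts of the cut copy in (iii).

For the last thin set of a layer we have $2\mu$ blocks and $2\mu$ transposed pairs of classes for $S,-S$. A diagonal block together with one such pair is a class for $X$ equal to its own transpose. A transposed pair of blocks together with two such pairs gives a transposed pair of classes for $X$.

With $\nu=2c\mu$ and $f=2|\mathcal I|$, the outcome over each of the three groups is this:

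\smallskip
(a) $\nu$ classes for each member of each of its two lists, and separately their transposes;

(b) $2\nu$ further classes for $X$, permuted by transposition, of which exactly $f$ are fixed.
\smallskip

Tensor with a symmetric permutation matrix of order $2^{\beta'}$ having $2^\beta$ fixed points. This multiplies $\nu$ by $2^{\beta'}$ and $f$ by $2^\beta$. For suitable bounded $\beta'\ge\beta\ge1$ we obtain $f^2=2\nu$.

Let $W$ be the direct sum of the resulting designs over the three groups. They have a common slot set $\mathcal J$, whose size is a bounded power of two. So $W$ has order $|\mathcal J|n$, and its type is proportional to $(s_1,\dots,s_k)$. As cells we take the products of $\mathcal J$ with the clusters of Section~3.2.

It remains to give labels for a pair of shapes. A class and a pair of points of its group determine a set of entries of $W$. This set has one nonzero entry if the difference of the points lies in the set that the class partitions, and none otherwise. Number the $\nu$ classes for each member of a list in (a). Each bundle of Section~3.3, with each number, then gives a label. The transposed classes in (a) supply the transposes of these labels for the opposite pair of shapes. Finally, each class in (b), with each pair of points of its group, gives a label. The total is
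\[ 2\nu\sum_{X\ne X'}g_Xg'_{X'}+2\nu\sum_Xg_Xg'_X=2\nu\cdot32^2=(32f)^2.\]
For equal shapes, a label is its own transpose exactly when it comes from a fixed class in (b) and the same position in both clusters. There are $32f$ such labels.

Thus (W1) and (W2) hold with $r=32|\mathcal J|$ and $\lambda=32f$. Section~3.1 gives a full symmetric design of order $2^tn$ with $t$ bounded. Its type is proportional to $(s_1,\dots,s_k)$ and sums to $2^tn$, so it is $(2^ts_1,\dots,2^ts_k)$. This completes the induction and proves Theorem A.

\section{Arbitrary weights}

For Theorem B, assume $\epsilon<1$ and put $t=t(2k)$ and $m=k2^t+1$. Regard the Clifford algebra with $m$ generators of square $-1$ as a twisted group algebra of $\Z_2^m$ \cite{AM}. Left multiplications by the generators are anticommuting skew signed permutation matrices $e_1,\dots,e_m$ with disjoint supports. Right multiplication by $\prod(1+e_j)$ is a Hadamard matrix $\Phi$. Both $\Phi$ and $\Phi^T$ commute with all the $e_j$.

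Choose a power of two $w+1\ge2/\epsilon$ and take the first gate of Section~2.2. Multiply it on the right by $z$ times a tensor power of $H$, and pass to the regular representation of $\Z_{2w+2}\times\Z_2^2$. The result is a weighing matrix $P$ whose order is a power of two and whose density is $w/(2w+2)$. It is supported on the differences $[1,w]$, so its support is disjoint from that of $P^T$. Put
\[ G=N\tens P\tens\Phi+N^T\tens P^T\tens\Phi^T,\qquad N=\begin{pmatrix}1&-1\\1&-1\end{pmatrix}.\]
Since $N^2=0$ and $NN^T+N^TN=4I$, this is a symmetric weighing matrix. Its order $L$ is a power of two, and its weight is $g=Lw/(w+1)\ge(1-\epsilon/2)L$. Let the $e_j$ act on the last factor. They commute with $G$, and their supports are disjoint from that of $e_mG$ because $P$ has zero diagonal.

Write $n=2^tLn'$ and $s_a=2^t(gb_a+b_a')+r_a$, with $0\le b_a'<g$ and $0\le r_a<2^t$. If $t'$ is large enough, then $n'$ is an integer with $\epsilon n'/2\ge kg$. Hence
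\[ \sum_a(b_a+b_a')\le\frac{1-\epsilon}{1-\epsilon/2}\,n'+kg\le n'.\]
Theorem A gives a symmetric design $W(x,x')$ of order $2^tn'$ and type $2^t(b_1,\dots,b_k,b_1',\dots,b_k')$. Choose $y_1,\dots,y_{m-1}$ so that $r_a$ of them equal $x_a$ for each $a$ and the rest vanish. Then
\[ \sum_{j<m}y_je_j\tens I+e_mG\tens W(x,0)+e_m\tens W(0,x)\]
is a sum of skew, pairwise anticommuting matrices with disjoint supports. Its square is $-(\sum_as_ax_a^2)I$, so it is the required $OD(n;s_1,\dots,s_k)$.

\begin{thebibliography}{99}\itemsep 0pt

\bibitem{AM} H. Albuquerque \& S. Majid.
\newblock Clifford algebras obtained by twisting of group algebras.
\newblock {\em J. Pure Appl. Algebra} 171:133--148, 2002.

\bibitem{Cra} R. Craigen.
\newblock Signed groups, sequences, and the asymptotic existence of Hadamard matrices.
\newblock {\em J. Combin. Theory A} 71:241--254, 1995.

\bibitem{Cra2} R. Craigen.
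\newblock Constructing weighing matrices by the method of weaving.
\newblock {\em J. Combin. Des.} 3:1--13, 1995.

\bibitem{DS} S. Drappeau \& X. Shao.
\newblock Weyl sums, mean value estimates, and Waring's problem with friable numbers.
\newblock {\em Acta Arith.} 176:249--299, 2016.

\bibitem{DJ} C. Du \& Y. Jiang.
\newblock Golay complementary sequences of arbitrary length and asymptotic existence of Hadamard matrices.
\newblock Preprint, arXiv:2401.15381.

\bibitem{EKLO} R. Egan, I. Kotsireas, S. London \& P. \'O Cath\'ain.
\newblock Recent progress in the construction of Hadamard matrices.
\newblock Preprint, arXiv:2610.27175.

\bibitem{GS} A.V. Geramita \& J. Seberry.
\newblock {\em Orthogonal Designs: Quadratic Forms and Hadamard Matrices}.
\newblock Marcel Dekker, 1979.

\bibitem{Gha} E. Ghaderpour.
\newblock Signed group orthogonal designs and their applications.
\newblock Preprint, arXiv:1502.07668.

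\bibitem{GK} E. Ghaderpour \& H. Kharaghani.
\newblock The asymptotic existence of orthogonal designs.
\newblock {\em Australas. J. Combin.} 58:333--346, 2014.

\bibitem{GoS} J.M. Goethals \& J.J. Seidel.
\newblock Orthogonal matrices with zero diagonal.
\newblock {\em Canad. J. Math.} 19:1001--1010, 1967.

\bibitem{Har} G. Harcos.
\newblock Waring's problem with small prime factors.
\newblock {\em Acta Arith.} 80:165--185, 1997.

\bibitem{Kha} H. Kharaghani.
\newblock New class of weighing matrices.
\newblock {\em Ars Combin.} 19:69--72, 1985.

\bibitem{Lin} Yu.V. Linnik.
\newblock On the least prime in an arithmetic progression I, II.
\newblock {\em Mat. Sbornik} 15:139--178 and 347--368, 1944.

\bibitem{Maj} S. Majid.
\newblock Gauge theory on nonassociative spaces.
\newblock Preprint, arXiv:math/0506453.

\bibitem{Miy} M. Miyamoto.
\newblock A construction of Hadamard matrices.
\newblock {\em J. Combin. Theory A} 57:86--108, 1991.

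\bibitem{MX} M. Muzychuk \& Q. Xiang.
\newblock Symmetric Bush-type Hadamard matrices of order $4m^4$ exist for all odd $m$.
\newblock {\em Proc. Amer. Math. Soc.} 134:2197--2204, 2006.

\bibitem{Rob} P.J. Robinson.
\newblock A non-existence theorem for orthogonal designs.
\newblock {\em Utilitas Math.} 10:179--184, 1976.

\bibitem{Seb} J. Seberry Wallis.
\newblock On the existence of Hadamard matrices.
\newblock {\em J. Combin. Theory A} 21:188--195, 1976.

\bibitem{Tur} R.J. Turyn.
\newblock An infinite class of Williamson matrices.
\newblock {\em J. Combin. Theory A} 12:319--321, 1972.

\bibitem{WB} P. Wocjan \& T. Beth.
\newblock New construction of mutually unbiased bases in square dimensions.
\newblock {\em Quantum Inf. Comput.} 5:93--101, 2005.

\bibitem{Part} An asymptotic form of the Hadamard conjecture.
\newblock Preprint, arXiv:2612.12372.

\bibitem{Skew} Skew and symmetric Hadamard matrices.
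\newblock Preprint, arXiv:2612.12658.

\end{thebibliography}
\end{document}
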